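\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,esint}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}{Conjecture}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\Ric{\mathrm{Ric}}
\def\scal{\mathrm{scal}}
\def\vol{\mathrm{vol}}
\def\RCD{\mathrm{RCD}}
\def\lip{\operatorname{lip}}
\def\tr{\operatorname{tr}}
\def\dist{\operatorname{dist}}
\def\loc{\mathrm{loc}}

\begin{document}

\title[Positive mass theorem on RCD spaces]{Positive mass theorem and its rigidity on non-collapsed RCD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the positive mass theorem, with rigidity, in all dimensions $n\geq3$ for locally non-collapsed RCD spaces without boundary whose scalar curvature, measured by volumes of small balls, is nonnegative almost everywhere. The singular set may be dense, and at infinity we assume only $C^0$ decay of order greater than $(n-2)/2$. In particular, Gromov's Euclidean $C^0$-rigidity conjecture holds on Alexandrov spaces and non-collapsed Ricci limits without boundary. We also prove torus rigidity for these spaces. The main tool is a weighted logarithmic Sobolev inequality with the Euclidean constant. The smooth positive mass theorem is not used.
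\end{abstract}

\maketitle

\section{Introduction}

Scalar curvature measures how far the volume of a small ball falls short of the Euclidean value. This description involves only distances and volumes, so it makes sense on spaces with no differentiable structure. For Ricci curvature, the passage to such spaces has led to the theory of RCD spaces. For scalar curvature, it is a basic problem whether the global theorems survive. We study this problem for the positive mass theorem.

\begin{defn}\label{defn:RCD}
Let $n\geq3$. A complete connected length space $X$ is a locally RCD $n$-space if every point has a neighbourhood isometric to an open subset of a non-collapsed $\RCD(K,n)$ space, with $K$ depending on the point, and no tangent cone of $X$ is a Euclidean half-space. With $\vol=\mathcal H^n$ and $\omega_n$ the volume of the Euclidean unit ball, we put
\[
\vartheta_r(x)=\frac{\vol (B_r(x))}{\omega_nr^n},\qquad \scal(x)=\liminf_{r\to0}\,6(n+2)\,\frac{1-\vartheta_r(x)}{r^2}.
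\]
\end{defn}

This class contains all complete smooth manifolds, on which $\scal$ is the usual scalar curvature. It also contains all non-collapsed Ricci limit spaces and Alexandrov spaces without boundary \cite{DPG,Pet}. The singular set may be dense, and $X$ need not be a topological manifold.

\begin{defn}\label{defn:AF}
A locally RCD $n$-space $X$ is asymptotically flat if there are a compact set $\Omega$ and a locally bi-Lipschitz homeomorphism $x:X\setminus\Omega\to\{|x|>r_0\}\subset\R^n$ such that the sets $\Omega\cup\{|x|\leq r\}$ are compact, and the metric tensor defined by $g^{ij}=\langle\nabla x^i,\nabla x^j\rangle$ satisfies
\[
|g-\delta|\leq C|x|^{-\tau}\quad\text{almost everywhere, for some }\tau>\tfrac{n-2}2 .
\]
Its mass is $m(X)=\liminf_{R\to\infty}M_R/\big(2(n-1)|\mathbb S^{n-1}|\big)$, where
\[
M_R=\int\big(\partial_i\partial_j\chi_R-\delta_{ij}\Delta\chi_R\big)(g_{ij}-\delta_{ij})\,dx,\qquad \chi_R=\chi(\cdot/R).
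\]
Here $0\leq\chi\leq1$ is a fixed radial cutoff, equal to $1$ on $B_1$ and to $0$ outside $B_2$, such that $(1-\chi)^{1/k}$ is smooth for every $k\in\mathbb N$. The usual cutoffs built from $e^{-1/s}$ have this property.
\end{defn}

If $g$ is $C^1$, integration by parts shows that $M_R$ is an average of the ADM flux integrals over $R\leq r\leq 2R$. So $m(X)$ is the ADM mass whenever the latter exists. Averaged masses of this type appear in \cite{LL,BG24}.

For smooth manifolds, the positive mass theorem is due to Schoen--Yau \cite{SY79} and Witten \cite{Wit}; see Bi--Hao--He--Shi--Zhu \cite{BHHSZ} and Brendle--Wang \cite{BW} for high dimensions. It has since been extended in two directions.

The first weakens the asymptotics. Gromov \cite[Section 3.11]{Gro4} conjectured that a metric on $\R^n$ with $\scal\geq0$ and $|g-\delta|=o(|x|^{2-n})$ is flat. This was proved for $n=3$ by Mazurowski--Yao \cite{MY} and You--Zhang \cite{YZ}, and for $n\geq4$ by Chu--Lee--Wan \cite{CLW}. At the rate $\tau>(n-2)/2$, a $C^0$ positive mass theorem is known on $\R^3$ \cite{MY}. In all dimensions, Burkhardt-Guim \cite{BG26} proved the inequality, without rigidity, for metrics on $\R^n$ uniformly close to $\delta$.

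The second weakens the local regularity. Metrics with Sobolev coefficients on a smooth manifold are treated in \cite{LL,LLS,GH,LeF}. Shi--Sun--Wang \cite{SSW} allow low-dimensional singular sets of RCD type in asymptotically hyperbolic manifolds. These results need a smooth manifold, at least away from a small closed set. A synthetic bound for integral current spaces is proposed in \cite{ICS}, where it is noted that torus rigidity fails in that generality. Gromov has suggested that a lower bound on another curvature is the right substitute for smoothness. We paraphrase \cite[Section 1]{GroD}; see also \cite{Gro4}.

\begin{conj}[Gromov]\label{conj}
On Alexandrov spaces, the scalar curvature defined by volumes of small balls obeys the same global theorems as on smooth manifolds.
\end{conj}

Our main result confirms this for the positive mass theorem. It holds in the larger class of Definition~\ref{defn:RCD} and with $C^0$ asymptotics.

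\begin{thm}\label{thm:main}
Let $X$ be an asymptotically flat locally RCD $n$-space, $n\geq3$, with $\scal\geq0$ almost everywhere. Then $m(X)\geq0$. If $m(X)=0$, then $X$ is isometric to $\R^n$.

In particular, if $|g-\delta|=o(|x|^{2-n})$, then $X$ is isometric to $\R^n$.
\end{thm}

The last assertion follows from the others because $|M_R|\leq CR^{n-2}\sup_{|x|\geq R}|g-\delta|$. For smooth $X$ it is the theorem of \cite{CLW,MY,YZ}. The same method extends the torus rigidity theorem of \cite{SYm,GL}. The degree is defined in Section~\ref{sec:prelim}.

\begin{thm}\label{thm:torus}
Let $X$ be a compact locally RCD $n$-space, $n\geq3$, with $\scal\geq0$ almost everywhere. If there is a Lipschitz map $X\to\mathbb T^n$ of nonzero degree, then $X$ is a flat torus.
\end{thm}

\begin{rem}
The lower Ricci bound is only qualitative, but it cannot be dropped; see Appendix~\ref{sec:append}. We treat one end, and we do not discuss whether $m(X)$ depends on the chart. The continuous metrics of \cite{MY,BG26} are covered only when they are locally RCD.
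\end{rem}

No Ricci flow or Dirac index theory is available on these spaces, and a minimal hypersurface in an RCD space need not be RCD. We proceed differently. In Section~\ref{sec:weight} we show, with no curvature assumption, that a periodic space mapping to $\R^n$ with nonzero degree carries a measure $\nu$ satisfying a logarithmic Sobolev inequality with the Euclidean constant. Testing it with narrow Gaussians shows that the density of $\nu$ is subharmonic where $\scal\geq0$ (Section~\ref{sec:sub}). Testing it with wide Gaussians bounds the flux of this density by the mass (Section~\ref{sec:mass}). If the mass vanishes, the density tends to $1$, and the resulting unweighted inequality removes all singularities (Section~\ref{sec:rigid}).

Several ideas are borrowed. The construction of $\nu$ is a finite-dimensional version of the weighted descent of Schoen--Yau \cite{SYm}, with barriers as in Gromov's $\mu$-bubbles \cite{Gro4}. Area is replaced by a functional related to Bobkov's Gaussian isoperimetric functional \cite{Bob} and to threshold dynamics \cite{EO}. The last step of the descent follows the Knothe--Gromov proof of the isoperimetric inequality \cite[Appendix I]{MS}. The passage to a periodic space goes back to Lohkamp \cite{Loh}. The regularity argument uses techniques from \cite{CC,CJN}; see \cite{AS,HZ} for regularity of RCD spaces under other hypotheses.

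\section{Non-collapsed RCD spaces and degree}\label{sec:prelim}

In this section we collect the known results that we use. We write $\lip\phi$ for the pointwise Lipschitz constant. Integrals with no measure indicated are taken with respect to $\vol$. The symbol $O(t^\infty)$ means $O(t^k)$ for every $k$, and similarly for $O(R^{-\infty})$.

\begin{thm}\label{thm:facts}
The following hold on a non-collapsed $\RCD(K,n)$ space $Z$, with locally uniform constants.
\begin{enumerate}
\item[(a)] The function $e^{-Cr^2}\vartheta_r(x)$ is nonincreasing for $r\leq1$, and its limit $\vartheta_0(x)$ lies in $(0,1]$. Almost every point is regular, that is, has $\vartheta_0=1$. If $r_i\to0$ and $\vartheta_{Lr_i}(x_i)\to1$ for every $L$, then $(Z,d/r_i,x_i)$ converges to $\R^n$ \cite{DPG}.
\item[(b)] For each $\e>0$, almost all of $Z$ is a countable disjoint union of Borel sets that are $(1+\e)$-bi-Lipschitz to subsets of $\R^n$ \cite{MN,DPG}.
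\item[(c)] An open set with no half-space tangent cone is a topological $n$-manifold outside a relatively closed set $\Sigma$ of Hausdorff dimension at most $n-2$. The set $\Sigma$ contains no regular point \cite{KM}.
\item[(d)] Local doubling and Poincar\'e inequalities hold, and $\lip\phi=|\nabla\phi|$ almost everywhere for Lipschitz $\phi$ \cite{Che}. The distance $d_y$ from a point satisfies $\Delta d_y^2\leq2n+Cd_y^2$ as measures \cite{Gi15}. Concentric balls of radii comparable to $r$ admit cutoffs with $r|\nabla\zeta|+r^2|\Delta\zeta|\leq C$ \cite{MN}.
\item[(e)] The heat flow $H_s$ maps bounded functions to Lipschitz ones, and $|\nabla H_s\phi|\leq e^{-Ks}H_s|\nabla\phi|$. Its kernel and the gradient of its kernel obey Gaussian bounds \cite{AGS,JLZ}.
\item[(f)] If $\Delta b$ is constant on $B_{2r}$, then $\sup_{B_r}|\nabla b|\leq C(r^{-1}\sup_{B_{2r}}|b|+r|\Delta b|)$ \cite{Jia}. Moreover $\nabla^2b\in L^2_\loc$, $\tr\nabla^2b=\Delta b$, and $\frac12\Delta|\nabla b|^2\geq|\nabla^2b|^2+K|\nabla b|^2$ \cite{Gi18,Han}.
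\item[(g)] Along a convergent sequence of such spaces, harmonic functions bounded in $W^{1,2}$ on a ball subconverge to a harmonic function, strongly in $W^{1,2}$ on smaller balls \cite{AH}.
\end{enumerate}
\end{thm}

We also use the local boundedness and weak Harnack inequalities for uniformly elliptic operators in divergence form \cite[Theorems 8.17 and 8.18]{GT}.

Suppose that $D$ is a topological $n$-manifold outside a closed set $\Sigma$ as in (c), and that $U:D\to\R^n$ is proper and locally Lipschitz. Then $U(\Sigma)$ is closed and $\mathcal H^{n-1}$-null, so its complement is connected and dense. We define $\deg U$ as the degree over this complement. It is taken modulo $2$, or in $\mathbb Z$ if $D\setminus\Sigma$ is oriented. A proper locally Lipschitz homotopy maps $\Sigma\times[0,1]$ to a closed null set, so it preserves the degree. A map of nonzero degree has closed dense image, so it is onto. The same definition applies to maps into $\mathbb T^n$.

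\section{Choice of the weight}\label{sec:weight}

Throughout this section, $Y$ is a proper length space with $\vol=\mathcal H^n$ locally finite. We assume that it satisfies (b) and is a manifold outside a set $\Sigma$ as in (c). A lattice $\Gamma\subset\R^n$ acts on $Y$ by isometries, and $F:Y\to\R^n$ is a proper equivariant Lipschitz map of nonzero degree. No curvature condition is imposed.

A \emph{test pair} consists of a Lipschitz function $\phi$ with $\int\phi^2>0$ and a continuous function $G\geq0$, both compactly supported, such that $\lip\phi\leq G$ almost everywhere. For $t>0$ put
\[
E_t(\phi,G)=4tG^2-\phi^2\log\frac{\phi^2}{\int\phi^2\,d\vol}-\Big(n+\frac n2\log4\pi t\Big)\phi^2 .
\]
The sharp logarithmic Sobolev inequality on $\R^n$ says that $\int E_t(\phi,|\nabla\phi|)\,dx\geq0$.

\begin{thm}\label{thm:weight}
There is a nonzero $\Gamma$-invariant Radon measure $\nu$ on $Y$ such that, for all test pairs and all $t>0$,
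\begin{equation}\label{eqn:LS}
\int_YE_t(\phi,G)\,d\nu\geq0 .
\end{equation}
\end{thm}

The next lemma plays the role of the stability inequality of a minimal hypersurface. We write $\gamma_t(z)=(4\pi t)^{-k/2}e^{-|z|^2/4t}$ on $\R^k$, and $\mathbf1=(1,\dots,1)\in\R^N$.

\begin{lma}\label{lma:slice}
Let $\mu$ be a Borel measure on a metric space $D$. Let $p_1,\dots,p_N\geq0$ be Borel functions with $\sum p_j=1$ and $\int p_j\,d\mu\leq q_j$, where $0<q_j<\infty$. Let $h$ be a Borel function, and put $U_v=\langle v,p\rangle+h$ for $v\in\R^N$. Suppose that $\mu_v$ is a measurable family of measures, concentrated on $\{U_v=0\}$, such that $\int_\R\mu_{v-s\mathbf1}\,ds\leq\mu$ for all $v$.

Given $\e>0$ and $t_1,\dots,t_N>0$, there is a set of $v$ of positive measure for each of which some $\xi\in(0,\infty)^N$ satisfies
\[
\int p_j\,\langle\xi,p\rangle\,d\mu_v\leq(1+2\e)^2\,q_j\,\gamma_{t_j}(v_j)\,\xi_j\qquad\text{for all }j .
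\]
\end{lma}

\begin{proof}
The function $\mathcal C(v)=\int[(U_v)_+-h_+]\,d\mu$ is convex, and $\mathcal C(v)\leq\sum q_j(v_j)_+$. Put $\Psi_j(s)=\int(s+z)_+\gamma_{t_j}(z)\,dz$. Then $\Psi_j(s)\geq s_+$ and $\Psi_j''=\gamma_{t_j}$. The function
\[
J(v)=\sum_jq_j\Big((1+\e)\Psi_j(v_j)-\frac\e2v_j\Big)-\mathcal C(v)\ \geq\ \frac\e2\sum_jq_j|v_j|
\]
is semiconcave and has a minimum point $\hat v$. Apply Jensen's lemma \cite[Lemma A.3]{CIL} to $J+|v-\hat v|^4$. For each $r>0$, the Alexandrov Hessian satisfies $D^2J\geq-12r^2$ on a subset of $B_r(\hat v)$ of positive measure. For small $r$ this gives, on that subset,
\[
D^2\mathcal C(v)\leq B:=(1+2\e)\operatorname{diag}\big(q_j\gamma_{t_j}(v_j)\big).
\]

Next, $U_{v-s\mathbf1}=U_v-s$. So for $0\leq f\in C_c^\infty(\R^N)$ and $\zeta\in\R^N$,
\begin{align*}
\int\mathcal C\,\partial_\zeta^2f\,dv&=\sqrt N\int_{\mathbf1^\perp}\int_Df\big(v'-U_{v'}(x)\mathbf1\big)\langle\zeta,p(x)\rangle^2\,d\mu(x)\,dv'\\
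&\geq\int f(v)\int_D\langle\zeta,p\rangle^2\,d\mu_v\,dv .
\end{align*}
The Alexandrov Hessian is the density of the absolutely continuous part of the distributional Hessian. Hence $A:=\int p\otimes p\,d\mu_v\leq D^2\mathcal C(v)$ for almost every $v$.

We conclude that $0\leq A\leq B$ as quadratic forms, for a set of $v$ of positive measure. For such $v$, the matrix $B^{-1}A$ has nonnegative entries and spectral radius at most $1$. The vector $\xi=\sum_{k\geq0}(1+2\e)^{-k}(B^{-1}A)^k\mathbf1$ is positive, and $A\xi\leq(1+2\e)B\xi$ componentwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weight}]
Summing $E_t(\phi,G)$ over its $\Gamma$-translates gives a continuous function on the compact space $Y/\Gamma$. Finite sums of such functions form a convex cone, because $E_t$ is homogeneous of degree two. By the Hahn--Banach theorem, it suffices to show that no element of this cone is everywhere negative.

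Suppose that one is. Let $(\phi_j,G_j,t_j)$ run through the triples in this sum and all their translates. Write $E_j=E_{t_j}(\phi_j,G_j)$ and
\[
\rho_j=\phi_j^2,\qquad q_j=\int\rho_j,\qquad P=\sum\rho_j,\qquad p_j=\rho_j/P,\qquad T=\sum p_jt_j .
\]
Since $E_j\geq0$ where $\phi_j=0$, we have $P>0$. By periodicity there is $\eta>0$ such that
\begin{equation}\label{eqn:neg}
P^{-1}\sum_jE_j\leq-\eta\quad\text{on }Y .
\end{equation}

Put $\Lambda=2\operatorname{Lip}F$, and choose $L$ so large that $k=\pi\Lambda/L$ satisfies $nk^2\max t_j<\eta/2$. Let $D=F^{-1}((-L,L)^n)$. We keep only the $N$ indices for which $\phi_j$ or $G_j$ is not identically zero on $D$. For $a=1,\dots,n$ and $v^a\in\R^N$, define on $D$
\[
H^a=k\tan\frac{\pi F^a}{2L},\qquad U^a=\langle v^a,p\rangle+2TH^a .
\]
The function $\langle v^a,p\rangle$ is bounded and $T\geq\min t_j$. So the linear homotopy from $U=(U^1,\dots,U^n)$ to $H$ is proper. Hence $\deg U=\deg F\neq0$, and $U$ has a zero for every choice of $v^1,\dots,v^n$.

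Fix $\e\in(0,1)$. By (b) and the Lusin--Whitney theorem, there is a null set $\mathcal N$ such that $D\setminus\mathcal N$ is a countable disjoint union of Borel sets with the following properties. Each is identified with a subset of $\R^n$ by a $(1+\e)$-bi-Lipschitz map. On each, $\phi_j$ and $F$ are restrictions of $C^1$ functions satisfying $|d\phi_j|\leq(1+\e)G_j$ and $|dF^a|\leq\Lambda$. All differentials and Hausdorff measures in the rest of the proof are Euclidean ones in these charts. Note that
\begin{equation}\label{eqn:barrier}
2|dH^a|\leq k^2+(H^a)^2 .
\end{equation}

Call $(v^1,\dots,v^n)$ \emph{good} if every zero of $U$ lies outside $\mathcal N$ and has $\det dU\neq0$. By the area formula, $U(\mathcal N\cup\{\det dU=0\})$ is a null set. Replacing $v^a$ by $v^a-s\mathbf1$ replaces $U^a$ by $U^a-s$. So almost every tuple is good.

Let $\lambda_0$ be Lebesgue measure in the charts. For $a\geq1$ put
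\[
\lambda_a=\frac{\mathcal H^{n-a}}{|dU^1\wedge\dots\wedge dU^a|}\quad\text{on}\quad\{U^1=\dots=U^a=0,\ dU^1\wedge\dots\wedge dU^a\neq0\}\setminus\mathcal N .
\]
We now choose $v^a$ and $\xi^a\in(0,\infty)^N$ for $a=1,\dots,n$ in turn. We require that the measures $\mu_a=P\prod_{b\leq a}\langle\xi^b,p\rangle\,\lambda_a$ satisfy
\begin{equation}\label{eqn:induct}
\int p_j\,d\mu_a\leq(1+2\e)^{n+2a}\,q_j\prod_{b\leq a}\gamma_{t_j}(v^b_j)\,\xi^b_j ,
\end{equation}
and that almost every continuation of $(v^1,\dots,v^a)$ is good.

Both requirements hold for $a=0$. Given them for $a-1$, apply Lemma~\ref{lma:slice} with $\mu=\mu_{a-1}$, $h=2TH^a$ and $\mu_{v^a}=P\prod_{b<a}\langle\xi^b,p\rangle\,\lambda_a$. Its hypothesis on $\mu_{v^a}$ is the coarea formula on the $C^1$ submanifolds carrying $\lambda_{a-1}$. The lemma gives \eqref{eqn:induct} for a set of $v^a$ of positive measure. By Fubini's theorem, almost all of these also meet the second requirement.

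The final tuple is good. Let $x$ be a zero of $U$; from now on everything is evaluated at $x$. Write $v_j=(v_j^1,\dots,v_j^n)\in\R^n$. The measure $\lambda_n$ has an atom of size $1/|\det dU|$ at $x$, so \eqref{eqn:induct} gives
\[
\frac{\rho_j\prod_a\langle\xi^a,p\rangle}{|\det dU|}\leq(1+2\e)^{3n}\,q_j\,\gamma_{t_j}(v_j)\prod_a\xi_j^a .
\]
Take logarithms and average with the weights $p_j$. Since $\sum_jp_j\log\xi^a_j\leq\log\langle\xi^a,p\rangle$, the vectors $\xi^a$ drop out. Put $w_j=v_j+2t_jH$. Then $\sum p_jw_j=U=0$, and therefore
\[
\sum_j p_j\frac{|v_j|^2}{4t_j}=\sum_j p_j\frac{|w_j|^2}{4t_j}+T|H|^2 .
\]
We obtain
\begin{equation}\label{eqn:lower}
\log|\det dU|\geq\sum_jp_j\Big(\log\frac{\rho_j}{q_j}+\frac n2\log4\pi t_j+\frac{|w_j|^2}{4t_j}\Big)+T|H|^2-6n\e .
\end{equation}

On the other hand, $\sum p_jw_j=0$ also gives
\[
dU=P^{-1}\sum_j2\phi_j\,w_j\otimes d\phi_j+2T\,dH .
\]
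Any $n\times n$ matrix satisfies $\log|\det A|\leq\|A\|_1-n$, where $\|A\|_1$ is the sum of the singular values. Using $2|\phi_j||w_j||d\phi_j|\leq\rho_j|w_j|^2/4t_j+4t_j|d\phi_j|^2$ and \eqref{eqn:barrier}, we get
\begin{equation}\label{eqn:upper}
\log|\det dU|\leq-n+\sum_jp_j\frac{|w_j|^2}{4t_j}+\frac{(1+\e)^2}P\sum_j4t_jG_j^2+T(nk^2+|H|^2).
\end{equation}
Comparing \eqref{eqn:lower} and \eqref{eqn:upper} gives
\[
0\leq P^{-1}\sum_jE_j+nk^2T+C\e,
\]
where $C$ depends only on the original triples. For small $\e$ this contradicts \eqref{eqn:neg}.
\end{proof}

\begin{rem}
By periodicity, $\vol$ and $\nu$ have polynomial growth. Truncation therefore extends \eqref{eqn:LS} to pairs with Gaussian decay. We use this without comment.
\end{rem}

\section{The weight under nonnegative scalar curvature}\label{sec:sub}

Let $Y$ and $\nu$ be as in Section~\ref{sec:weight}. Let $\mathcal O\subset Y$ be an open set that is locally isometric to open subsets of non-collapsed RCD spaces of dimension $n$. Assume that $\scal\geq0$ almost everywhere on $\mathcal O$. Put
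\[
K_t(x,y)=(4\pi t)^{-n/2}e^{-d(x,y)^2/4t},\qquad\theta_t(y)=\int K_t(\cdot,y)\,d\vol .
\]
We write $K_t$ also for the integral operator with this kernel.

The number $\theta_t(y)$ is the mean of $\vartheta_r(y)$ for the probability measure proportional to $r^{n+1}e^{-r^2/4t}dr$. So Theorem~\ref{thm:facts}(a) and the assumption on $\scal$ give, as $t\to0$,
\begin{equation}\label{eqn:theta}
\theta_t\leq1+Ct\ \text{ locally uniformly in }\mathcal O,\qquad(\theta_t-1)_+=o(t)\ \text{ almost everywhere in }\mathcal O.
\end{equation}
Testing \eqref{eqn:LS} with $\phi^2=K_t(\cdot,y)$ and $G=\phi\,d_y/4t$ gives, for every $y$ and $t$,
\begin{equation}\label{eqn:ODE}
2t\,\partial_t\log K_t\nu(y)\geq-\log\theta_t(y).
\end{equation}

\begin{prop}\label{prop:sub}
On $\mathcal O$ we have $\nu=\psi\,\vol$, where $\psi\in L^\infty_\loc\cap W^{1,2}_\loc$ is subharmonic.
\end{prop}

\begin{proof}
By \eqref{eqn:theta} and \eqref{eqn:ODE}, $e^{Ct}K_t\nu(y)$ is nondecreasing for small $t$. Hence $\nu(B_r(y))\leq Cr^n$ locally uniformly in $\mathcal O$, and $\nu$ has a locally bounded density $\psi$. At regular Lebesgue points, $K_t\nu\to\psi$ as $t\to0$. Integrating \eqref{eqn:ODE} from $0$, we find that $K_t\nu\geq(1-Ct)\psi$, and that $K_t\nu\geq(1-o(t))\psi$ almost everywhere.

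Work in a small ball contained in one of the RCD models. Let $c\geq0$ be Lipschitz and compactly supported there, with bounded Laplacian. By the symmetry of $K_t$ and Fatou's lemma,
\begin{equation}\label{eqn:fatou}
\liminf_{t\to0}\frac1t\int(K_tc-c)\,d\nu=\liminf_{t\to0}\frac1t\int c\,(K_t\nu-\psi)\geq0 .
\end{equation}

We now bound $K_tc$ from above at a regular point $x$ near the support of $c$. Write $K_s=K_s(x,\cdot)$. Let $f\geq0$ be Lipschitz and compactly supported in the ball. Testing the Laplacian comparison for $d_x^2$ with $fK_s$ gives
\[
\partial_s\int fK_s\leq-\int\langle\nabla K_s,\nabla f\rangle+\frac Cs\int f\,d_x^2\,K_s .
\]
Fix a small $\rho>0$. Let $\zeta$ be a cutoff supported in $B_\rho(x)$ and equal to $1$ on $B_{\rho/2}(x)$. Take $f=c-c_\rho\zeta$, where $c_\rho=\inf_{B_\rho(x)}c$. Then $f\leq C\rho$ on $B_{\rho/2}(x)$, so the right side is at most $\int K_s\Delta c+C\rho+O(s^\infty)$. Integrate in $s$ and use $K_t\zeta\leq\theta_t$. This gives
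\[
K_tc(x)-c(x)\leq\int_0^t(K_s\Delta c)(x)\,ds+c_\rho\,(\theta_t(x)-1)_++C\rho t+O(t^\infty).
\]
By \eqref{eqn:theta}, $(K_tc-c)/t$ is bounded above, and its upper limit is at most $\Delta c+C\rho$ almost everywhere. Points at a definite distance from the support of $c$ contribute $O(t^\infty)$ to \eqref{eqn:fatou}. Letting $t\to0$ and then $\rho\to0$, we obtain
\begin{equation}\label{eqn:veryweak}
\int\psi\,\Delta c\geq0 .
\end{equation}

Finally, let $\zeta$ be a cutoff with bounded Laplacian, and put $\psi_s=H_s(\zeta\psi)$ in the model. Let $f\geq0$ be bounded and supported in a ball $B$ compactly contained in the interior of $\{\zeta=1\}$. Applying \eqref{eqn:veryweak} to $c=\zeta H_sf$ and using the Gaussian bounds gives
\[
\int f\Delta\psi_s=\int\zeta\psi\,\Delta H_sf\geq-\int\psi\big(2|\nabla\zeta||\nabla H_sf|+|\Delta\zeta|H_sf\big)\geq-o(1)\|f\|_{L^1}.
\]
So $\Delta\psi_s\geq-o(1)$ on $B$, and $\psi_s$ is bounded. By the Caccioppoli inequality, $\psi_s$ is bounded in $W^{1,2}_\loc(B)$. The proposition follows on letting $s\to0$.
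\end{proof}

\begin{lma}\label{lma:relax}
The inequality \eqref{eqn:LS} remains true when $G$ is replaced by $|\nabla\phi|$ on $\mathcal O$.
\end{lma}

\begin{proof}
Let $\zeta_0,\dots,\zeta_k$ be a Lipschitz partition of unity such that $\zeta_1,\dots,\zeta_k$ are compactly supported in RCD charts of $\mathcal O$. In the $i$-th model, choose a compactly supported Lipschitz function $\phi_i$ equal to $\phi$ near the support of $\zeta_i$. The functions $\phi_s=\zeta_0\phi+\sum_{i\geq1}\zeta_iH_s\phi_i$ converge uniformly to $\phi$. By Theorem~\ref{thm:facts}(d) and (e), $\phi_s$ forms a test pair with a function of the form
\[
G_s=\zeta_0G+\sum_{i\geq1}\zeta_ie^{Cs}H_s|\nabla\phi_i|+o(1).
\]
The density $\psi$ is bounded on the supports of $\zeta_1,\dots,\zeta_k$. Letting $s\to0$ therefore gives \eqref{eqn:LS} with $\zeta_0G+(1-\zeta_0)|\nabla\phi|$ in place of $G$. Now let $\zeta_0$ decrease to the indicator function of $Y\setminus\mathcal O$.
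\end{proof}

\section{Nonnegativity of the mass}\label{sec:mass}

In this section we prove the inequality in Theorem~\ref{thm:main} and begin the study of the equality case.

\begin{thm}\label{thm:nonneg}
Under the assumptions of Theorem~\ref{thm:main}, $m(X)\geq0$. If $m(X)=0$, then for all $t>0$ and all nonzero compactly supported Lipschitz functions $\phi$,
\begin{equation}\label{eqn:EucLS}
\int_XE_t(\phi,|\nabla\phi|)\,d\vol\geq0 .
\end{equation}
\end{thm}

\begin{proof}
We may assume that $\tau\leq n-2$. After enlarging $r_0$ and cutting off $x$, we have a Lipschitz map $F:X\to\R^n$ that equals $x$ where $|x|\geq2r_0$ and satisfies $|F|\leq2r_0$ elsewhere.

For large $R$ let $\Gamma=10R\,\mathbb Z^n$, let $Q=[-5R,5R)^n$, and let $r(z)=\dist(z,\Gamma)$. In $\R^n$, replace each ball of radius $4R$ centred on $\Gamma$ by a copy of $\{|F|\leq4R\}\subset X$. Glue along the spheres $\mathbb S=\{r=4R\}$, and give the resulting space $Y$ its length metric. The map $F$ extends equivariantly to $Y$ and has degree one.

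Sections~\ref{sec:weight} and~\ref{sec:sub} apply, with $\mathcal O=Y\setminus\mathbb S$. We normalize $\nu$ so that $\bar\nu=F_*\nu$ satisfies $\bar\nu(Q)=|Q|$. Put $\e=R^{-\tau}\log R$, and let $P_t$ be the Euclidean heat semigroup. Constants below are independent of $R$.

Local boundedness near $\{|x|=3R\}$ and the maximum principle give
\begin{equation}\label{eqn:bounded}
\psi\leq C\quad\text{on }\{r\circ F\leq3R\}.
\end{equation}
We will test \eqref{eqn:LS} with $\phi^2=\gamma_t(z)$, where $z=F-y$ and $y\in\R^n$. Write $u=P_t\bar\nu(y)$ and $q=\int\phi^2\,d\vol$. Then \eqref{eqn:LS} reads
\begin{equation}\label{eqn:test}
u\log q+2t\,\partial_tu+\int\Big(4tG^2-\frac{|z|^2}{4t}\phi^2\Big)d\nu\geq0 .
\end{equation}
With $e=(1+r\circ F)^{-\tau}$, an admissible choice of $G$ is given by $4tG^2=(1+Ce)\phi^2|z|^2/4t$.

\begin{claim}\label{claim:heat}
If $r(y)\geq3R$ and $R^{-6n}\leq t\leq R^3$, then $P_t\bar\nu(y)\leq1+C\e$.
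\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:heat}]
On $\{r\circ F\geq2R\}$ we have $e\leq CR^{-\tau}$. The remaining set has one component for each lattice point. On each, the integral of $e$ with respect to $\vol$ or $\nu$ is at most $CR^{n-\tau}$, by \eqref{eqn:bounded}. These components have $|z|\geq R$. Hence the suprema of $\gamma_t(z)(1+|z|^2/t)$ over them add up to at most $CR^{-n}$, uniformly in $t$. It follows that $q\leq1+CR^{-\tau}$ and
\[
\int e\,\frac{|z|^2}{4t}\phi^2\,d\nu\leq CR^{-\tau}\Big(t\,\partial_tu+\frac n2u\Big)+CR^{-\tau}.
\]
So \eqref{eqn:test} gives $t\,\partial_tu\geq-CR^{-\tau}(u+1)$. At $t=R^3$ we have $u=1+O(R^{-\infty})$, by periodicity. Integrating backwards in $t$ proves the claim.
\end{proof}

\begin{claim}\label{claim:TV}
We have $\psi\leq1+C\e$ on $\{r\circ F\leq3R\}$, and $|\bar\nu-dx|(Q)\leq C\e R^n$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:TV}]
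Put $\ell=R^{-n}$. Let $B$ be a ball of radius between $\ell$ and $1$, centred in $\{r\geq7R/2\}$. Let $B'$ be its dilate by the factor $1+R^{-n}$. For $t=R^{-6n}$ we have $1_B\leq(1+O(R^{-\infty}))P_t1_{B'}$. So Claim~\ref{claim:heat} gives $\bar\nu(B)\leq(1+C\e)|B|$. In particular, if $B\subset\mathcal O$, the Lebesgue mean of $\psi$ over $B$ is at most a number $S_*=1+C\e$.

Let $S_k$ be the essential supremum of $\psi$ on $\{\dist(F,\mathbb S)>4k\ell\}$. By the maximum principle, only points with $r\circ F\geq7R/2$ matter for this supremum. Local boundedness gives $S_1\leq C$. Apply the weak Harnack inequality to the nonnegative supersolution $S_k-\psi$ on balls of radius $4\ell$. For a fixed $c\in(0,1)$ this gives
\[
(S_{k+1}-S_*)_+\leq(1-c)(S_k-S_*)_+ .
\]
After $\lceil\log^2R\rceil$ steps, we find that $\psi\leq1+C\e$ outside the $R^{1-n}$-neighbourhood of $\mathbb S$.

By the bound on balls, this neighbourhood has $\bar\nu$-measure at most $C$ in $Q$. Also $|F_*\vol-dx|(Q)\leq CR^{n-\tau}$. So the positive part of $\bar\nu-dx$ has mass at most $C\e R^n$ in $Q$. The negative part has the same mass.
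\end{proof}

\begin{claim}\label{claim:flux}
As $R\to\infty$, we have $2\int\psi\,\Delta\chi_R\,dx\leq M_R+o(1)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:flux}]
Fix $\kappa\in(0,1)$ with $2\kappa<2\tau-(n-2)$, and put $t=R^{2-2\kappa}$. Let $h$ be the periodic tensor on $\R^n$ equal to $g-\delta$ on $\{R/4<r<4R\}$ and to $0$ elsewhere. Let $r(y)\geq R/2$. The region $\{r\circ F\leq R/4\}$ then contributes $O(R^{-\infty})$ to all terms of \eqref{eqn:test}. Define
\[
\mathcal R(y)=R^{-2\tau}+R^{-\tau}\int\gamma_{2t}(\cdot-y)\,d|\bar\nu-dx| .
\]

Since $\log q=\frac12P_t\tr h+O(R^{-2\tau})$, we have $u\log q=\frac12P_t\tr h+O(\mathcal R)$. By Lemma~\ref{lma:relax}, we may take $4tG^2=\phi^2g^{ij}z_iz_j/4t$ on $\mathcal O$. The contribution of $\mathbb S$ is $O(\mathcal R)$, because $\mathbb S$ is Lebesgue null. The last term in \eqref{eqn:test} is therefore
\[
-\int h_{ij}\frac{z_iz_j}{4t}\gamma_t(z)\,dx+O(\mathcal R)=-t\,\partial_i\partial_jP_th_{ij}-\frac12P_t\tr h+O(\mathcal R).
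\]
Thus
\begin{equation}\label{eqn:linear}
2\Delta P_t\bar\nu-\partial_i\partial_jP_th_{ij}\geq-C\mathcal R/t\quad\text{on }\{r\geq R/2\}.
\end{equation}
By Claim~\ref{claim:TV} and the choice of $\kappa$, we have $\int_Q\mathcal R/t\leq CR^{n-2-2\tau+2\kappa}\log R\to0$.

Extend $\chi_R$ periodically. For a large integer $N$ put
\[
c=\sum_{k<N}\frac{(-t\Delta)^k}{k!}(1-\chi_R).
\]
This function is bounded and vanishes on $\{r\leq R\}$. By Taylor's formula, $\nabla^2P_tc=-\nabla^2\chi_R+O(R^{-2\kappa N})$.

Write $1-\chi_R=\zeta^{2N}$, where $\zeta$ is the rescaling of a smooth function. Then $|(t\Delta)^k\zeta^{2N}|\leq CR^{-2\kappa k}\zeta^{2N-2k}$. So $c\geq0$ where $\zeta\geq C'R^{-\kappa}$, for a suitable $C'$, and $|c|\leq CR^{-2\kappa N}$ elsewhere. Hence also $\nabla^2P_t(c_+)=-\nabla^2\chi_R+O(R^{-2\kappa N})$.

Choose $N$ with $2\kappa N>n$. Multiply \eqref{eqn:linear} by $c_+$ and integrate over $Q$. We obtain
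\[
2\int_Q\Delta\chi_R\,d\bar\nu\leq\int_Q h_{ij}\partial_i\partial_j\chi_R\,dx+o(1).
\]
On $\{R\leq|x|\leq2R\}$, the density of $\bar\nu$ is
\[
\psi\sqrt{\det g}=\psi+\tfrac12\tr h+O(R^{-\tau}|\psi-1|+R^{-2\tau}).
\]
By Claim~\ref{claim:TV}, the error term contributes $O(\e R^{n-2-\tau})=o(1)$. The claim follows.
\end{proof}

We now work on $\{|F|\leq3R\}\subset X$, and regard $\chi_R$ as a compactly supported function there. By Claim~\ref{claim:TV}, for a suitable $C_1$ the superharmonic function $v=1+C_1\e-\psi$ satisfies
\[
\e\leq v\leq2,\qquad\int_{R/4\leq|x|\leq3R}v\leq C\e R^n .
\]
Let $\beta\in(0,1)$. Let $\zeta$ be a cutoff equal to $1$ on $\{R\leq|x|\leq2R\}$ and supported in $\{R/2<|x|<3R\}$. Testing with $\zeta^2v^{-\beta}$ gives
\[
\int\zeta^2v^{-1-\beta}|\nabla v|^2\leq C_\beta\int v^{1-\beta}|\nabla\zeta|^2\leq C_\beta\,\e^{1-\beta}R^{n-2}.
\]
Since $v^{1+\beta}\leq2v$, the Cauchy--Schwarz inequality yields $\int\zeta|\nabla\psi|\leq C_\beta\,\e^{1-\beta/2}R^{n-1}$. Therefore
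\[
\mu_R:=-\int\langle\nabla\psi,\nabla\chi_R\rangle=\int\psi\,\Delta\chi_R\,dx+O\big(\e^{1-\beta/2}R^{n-2-\tau}\big).
\]
The error tends to zero if $\beta$ is small. By Proposition~\ref{prop:sub} and Claim~\ref{claim:flux},
\begin{equation}\label{eqn:key}
0\leq2\mu_R\leq M_R+o(1).
\end{equation}
This proves that $m(X)\geq0$.

Suppose that $m(X)=0$. By \eqref{eqn:key}, $\mu_R\to0$ along a sequence of radii. On $D=\{|F|<R\}$ write $v=v_0+v_1$, where $v_0\in W^{1,2}_0(D)$ and $v_1$ is harmonic. By comparison, $0\leq v_0,v_1\leq v$. Since $v$ is superharmonic and $2\chi_R-v_0\geq0$,
\[
\int|\nabla v_0|^2=\int\langle\nabla v,\nabla v_0\rangle\leq2\mu_R\to0 .
\]
The Sobolev inequality holds on $X$, because $X$ has a Euclidean end and satisfies local Poincar\'e inequalities. Hence $v_0\to0$ in $L^2_\loc$. Local boundedness near $\{|x|=R/2\}$ and the maximum principle give $v_1\leq C\e$ on $\{|F|\leq R/2\}$. So $\psi\to1$ in $L^2_\loc(X)$, and \eqref{eqn:EucLS} follows from Lemma~\ref{lma:relax}.
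\end{proof}

\section{Rigidity}\label{sec:rigid}

In this section we complete the proofs of Theorems~\ref{thm:main} and~\ref{thm:torus}. We first show that \eqref{eqn:EucLS} leaves no room for singularities.

\begin{prop}\label{prop:reg}
Let $X$ be a locally RCD $n$-space with polynomial volume growth that satisfies \eqref{eqn:EucLS}. Then $X$ is a smooth manifold with a Riemannian metric $g$ of class $W^{2,p}_\loc$ for all $p<\infty$. If $\scal\geq0$ almost everywhere, then the scalar curvature of $g$ vanishes.
\end{prop}

\begin{proof}
Inequality \eqref{eqn:ODE} holds with $\nu=\vol$. It says that $\sqrt t\log\theta_t$ is nondecreasing. This quantity tends to $0$ as $t\to0$, so $\theta_t\geq1$ everywhere. Recall that $\theta_t$ is a mean of the numbers $\vartheta_r$. Taking $t=r^2$ and using the monotonicity in Theorem~\ref{thm:facts}(a), we get
\begin{equation}\label{eqn:pinch}
|\vartheta_r-1|\leq Cr^2\quad\text{locally uniformly}.
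\end{equation}
So every point is regular, and $X$ is a topological manifold. Moreover, small balls become Euclidean after rescaling, locally uniformly in the centre. We work in a small ball inside one RCD model.

\begin{claim}\label{claim:coord}
For small $r$, each ball $B_r(x)$ carries a harmonic map $\Phi$ to $\R^n$ such that
\[
|\nabla\Phi|\leq C,\qquad r^2\fint_{B_r(x)}|\nabla^2\Phi|^2\leq Cr .
\]
As $r\to0$, the rescaled maps converge to Euclidean coordinates, strongly in $W^{1,2}$ and uniformly in $x$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:coord}]
Test the nonnegative measure $2n+Cd_y^2-\Delta d_y^2$ with $(25r^2-d_y^2)_+$. The result is
\[
\int_{B_{5r}(y)}\big[(2n+Cd_y^2)(25r^2-d_y^2)-4d_y^2\big].
\]
This depends only on the volumes of balls centred at $y$. It vanishes for Euclidean volumes and $C=0$, so by \eqref{eqn:pinch} it is $O(r^{n+4})$. Hence $|\Delta d_y^2-2n|(B_{4r}(y))\leq Cr^{n+2}$.

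Solve $\Delta b=2n$ on $B_{4r}(y)$ with $w=b-d_y^2\in W_0^{1,2}$. Then $|w|\leq Cr^2$, and $|\nabla b|\leq Cr$ on $B_{3r}(y)$. Testing the equation for $w$ with $w$ gives $\fint|\nabla w|^2\leq Cr^4$. By the Poincar\'e inequality, $\fint|w|\leq Cr^3$. Since $|\nabla d_y^2|^2=4d_y^2$, it follows that
\[
\fint_{B_{3r}(y)}\big||\nabla b|^2-4b\big|\leq Cr^3 .
\]
By Theorem~\ref{thm:facts}(f), $\frac12\Delta(|\nabla b|^2-4b)\geq|\nabla^2b-2g|^2-Cr^2$, where $g$ is the metric tensor. Testing with a cutoff gives $\fint_{B_{2r}(y)}|\nabla^2b-2g|^2\leq Cr$.

Let $y_0=x$. Let $y_1,\dots,y_n$ correspond to the points $re_a/2$ under a Gromov--Hausdorff approximation by $\R^n$ sending $x$ to $0$. Let $b_0,\dots,b_n$ be the associated solutions. The functions $\Phi^a=(b_0-b_a)/r$ have the required properties, by Theorem~\ref{thm:facts}(g).
\end{proof}

\begin{claim}\label{claim:decay}
There is $\lambda\in(0,1/4)$ with the following property. If $r$ is small and $v$ is harmonic on $B_r(x)$ with $|\nabla v|\leq1$, then $A(s)=s^2\fint_{B_s(x)}|\nabla^2v|^2$ satisfies
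\[
A(\lambda r)\leq\tfrac12A(r)+Cr .
\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:decay}]
Take $\Phi$ from Claim~\ref{claim:coord}. Its Gram matrix has mean close to the identity. So there is $\xi\in\R^n$ with $|\xi|\leq C$ such that $v'=v-\xi\cdot\Phi$ satisfies $\fint_{B_r}\langle\nabla v',\nabla\Phi^a\rangle=0$ for all $a$. The Poincar\'e inequality gives
\[
\sum_a\fint_{B_r}\langle\nabla v',\nabla\Phi^a\rangle^2\leq C(A(r)+r).
\]
By the Poincar\'e and Chebyshev inequalities, the Gram matrix is at least $\frac12I$ outside a set of relative measure $Cr$. Where this holds, the vectors $\nabla\Phi^a$ form a basis of the tangent space. Hence $\fint_{B_r}|\nabla v'|^2\leq C(A(r)+r)$.

Fix $\lambda$. If $r$ is small, there is $\xi'$ with $|\xi'|\leq C$ such that $v''=v'-\xi'\cdot\Phi$ satisfies
\[
\fint_{B_{2\lambda r}}|\nabla v''|^2\leq C_n\lambda^2\fint_{B_r}|\nabla v'|^2 .
\]
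Indeed, on $\R^n$ this holds with $\xi'=\nabla v'(0)$, and the general case follows by contradiction from Theorem~\ref{thm:facts}(g). Bochner's inequality with a cutoff gives
\[
(\lambda r)^2\fint_{B_{\lambda r}}|\nabla^2v''|^2\leq C\fint_{B_{2\lambda r}}|\nabla v''|^2 .
\]
Since $v=v''+(\xi+\xi')\cdot\Phi$, we conclude that $A(\lambda r)\leq C\lambda^2A(r)+C_\lambda r$, with $C$ independent of $\lambda$. Now choose $\lambda$ small.
\end{proof}

Fix a small $r$ and a map $\Phi$ on $B_r(x)$. Iterate Claim~\ref{claim:decay} for the components of $\Phi$, at all centres in $B_{r/2}(x)$. This gives $A(s)\leq Cr(s/r)^{2\alpha}$ for some $\alpha>0$. By the Poincar\'e inequality and Campanato's criterion, $g^{ab}=\langle\nabla\Phi^a,\nabla\Phi^b\rangle$ is H\"older continuous and close to the identity near $x$. It also lies in $W^{1,2}$.

Consider any blow-up of $\Phi$ along points converging to a point $z$ near $x$. It is a harmonic map on $\R^n$ with constant Gram matrix $g^{ab}(z)$, hence it is linear. It follows that
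\[
|\Phi(z')-\Phi(z'')|_{g(z)}\big/d(z',z'')\to1\quad\text{as }z',z''\to z,\ z'\neq z''.
\]
So $\Phi$ is bi-Lipschitz near $x$, and it is open by invariance of domain. In this chart the distance is induced by $g=(g^{ab})^{-1}$. Harmonicity of the coordinates means that $\partial_a(\sqrt{\det g}\,g^{ab})=0$.

\begin{claim}\label{claim:system}
In this chart, $|\Delta_gg^{ab}|\leq C(1+|\partial g|^2)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:system}]
Bochner's inequality for linear combinations of the coordinates shows that $\Delta_gg^{ab}+C\delta^{ab}$ is a positive semidefinite matrix of measures. So it suffices to bound $g_{ab}\Delta_gg^{ab}$ from above. Put $w=\log\sqrt{\det g}$. Since $\Delta_gw=-\frac12g_{ab}\Delta_gg^{ab}+O(|\partial g|^2)$, we must show that $\Delta_gw\geq-C|\partial g|^2$.

Fix $y$, and change coordinates linearly so that $g(y)=\delta$. Test \eqref{eqn:EucLS} with $\phi^2=\gamma_t(z)$, where $z=x-y$. Cutting off inside the chart costs $O(t^\infty)$, which we omit. We have $z_az_b\gamma_t/4t=t\,\partial_a\partial_b\gamma_t+\frac12\delta_{ab}\gamma_t$. By harmonicity of the coordinates, the first term integrates to zero against $e^wg^{ab}$. With $q=\int e^w\gamma_t\,dx$, we obtain
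\[
q\log q+\int e^w\gamma_t\Big(\frac{|z|^2}{4t}-n+\frac12\sum_ag^{aa}\Big)dx\geq0 .
\]
Insert $e^w=1+w+O(|g-\delta|^2)$ and $\frac12\sum g^{aa}=\frac n2-w+O(|g-\delta|^2)$. This gives
\[
t\int w\,\Delta\gamma_t\,dx\geq-C\int|g-\delta|^2\gamma_{2t}\,dx .
\]

Return to the original coordinates. Let $\gamma_t^y$ be the Gaussian of the constant metric $g(y)$, normalized to have Lebesgue integral one. The last inequality becomes
\[
\int g^{ab}(y)\,(\partial_b\gamma^y_t)(y-x)\,\partial_aw(x)\,dx\geq-\frac Ct\int|g(x)-g(y)|^2\gamma_{Ct}(y-x)\,dx .
\]
Multiply by a test function $c(y)\geq0$ and integrate in $y$. Since $g\in W^{1,2}$, the right side has lower limit at least $-C\int c\,|\partial g|^2$ as $t\to0$.

For the left side, put $k^{ab}(y,z)=c(y)g^{ab}(y)\gamma_t^y(z)$. Integration by parts in $y$ turns it into
\[
-\iint(\partial_{y^b}k^{ab})(y,y-x)\,\partial_aw(x)\,dx\,dy .
\]
Here $\int\partial_{y^b}k^{ab}\,dz=\partial_b(cg^{ab})$ and $|\partial_yk|\leq C(|\partial c|+c|\partial g|)(y)\,\gamma_{Ct}(z)$. So the left side tends to $-\int\partial_b(cg^{ab})\,\partial_aw\,dx$. The resulting inequality is the weak form of $\Delta_gw\geq-C|\partial g|^2$.
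\end{proof}

By Claim~\ref{claim:system}, $g^{ab}$ is a H\"older continuous weak solution of an elliptic system with H\"older leading coefficients and a right side of quadratic growth. Such solutions are $C^{1,\beta}$ \cite[Chapter VI]{Gia}. Then $g^{cd}\partial_c\partial_dg^{ab}$ is locally bounded, so $g\in W^{2,p}_\loc$ for all $p<\infty$.

Transition maps between these charts solve $g^{ab}\partial_a\partial_bv=0$, so they are $C^3$ by the Schauder estimates. Whitney's theorem gives a compatible smooth structure, in which $g$ is still $W^{2,p}_\loc$.

Finally, $g$ is twice differentiable almost everywhere. At such a point, comparison with the second order Taylor polynomial of $g$ shows that $\scal$ is the scalar curvature of $g$ and that $\theta_t=1-\frac t3\scal+o(t)$. Since $\theta_t\geq1$, we have $\scal\leq0$ almost everywhere. This proves the last assertion.
\end{proof}

With Proposition~\ref{prop:reg}, the remaining step is the deformation argument of Schoen--Yau \cite{SY79}. Put $a=4(n-1)/(n-2)$, and fix $p>n$.

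\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:nonneg}, only the case $m(X)=0$ remains. We again assume $\tau\leq n-2$. By Proposition~\ref{prop:reg}, $X$ is a smooth manifold with a scalar-flat $W^{2,p}_\loc$ metric $g$.

Suppose that $\Ric(g)\neq0$. Choose a smooth compactly supported symmetric tensor $k$ with $\int\langle\Ric,k\rangle<0$. For small $s>0$, the scalar curvature of $g+sk$ is compactly supported. Its $L^p$ norm is $O(s)$, and its integral is at least $cs$ for some $c>0$.

Mollify $g+sk$ in a locally finite atlas. This gives a smooth metric $\tilde g$ such that $|\tilde g-(g+sk)|_g\leq s^2(1+|F|)^{-n}$, and such that the two scalar curvatures differ by at most $s^2e^{-j}$ in $L^p(\{j\leq|F|\leq j+1\})$ for all $j\geq0$.

The Sobolev inequality on $X$ bounds the Green function of $\tilde g$ by $Cd^{2-n}$, uniformly in $s$. So for small $s$ a Neumann series gives a smooth solution of
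\[
a\Delta_{\tilde g}v=\scal(\tilde g)\,v,\qquad|v-1|\leq Cs(1+|F|)^{2-n}.
\]
The metric $\hat g=v^{4/(n-2)}\tilde g$ is smooth, complete and scalar-flat. It is asymptotically flat of order $\tau$ in the chart $x$, and
\[
\hat g-g=\tfrac4{n-2}(v-1)\delta+O(|x|^{2-n-\tau})+O(|x|^{-n}).
\]
The Caccioppoli inequality gives $\int_{R\leq|x|\leq2R}|\nabla v|\leq CR$. Hence
\begin{align*}
M_R(\hat g)-M_R(g)&=-a\int(v-1)\Delta\chi_R\,dx+o(1)\\
&=-a\int\chi_R\,\Delta_{\tilde g}v\,d\vol_{\tilde g}+o(1).
\end{align*}
As $R\to\infty$ this tends to $-\int\scal(\tilde g)\,v\,d\vol_{\tilde g}\leq-cs+Cs^2$. For small $s$ we conclude that $\hat g$ has negative mass, which contradicts Theorem~\ref{thm:nonneg}.

Therefore $\Ric(g)=0$, and $g$ is smooth in harmonic coordinates. Its asymptotic volume ratio is $1$. By the Bishop--Gromov theorem, $X$ is isometric to $\R^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
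Pull back the covering $\R^n\to\mathbb T^n$ to $X$, and let $Y$ be a connected component. Let $\Gamma\subset\mathbb Z^n$ be its stabilizer, and let $F:Y\to\R^n$ be the lifted map. All components are translates of $Y$, so $\deg F\neq0$. Hence $F$ is onto and $\Gamma$ is a lattice.

By Theorem~\ref{thm:weight} and Proposition~\ref{prop:sub}, $\nu=\psi\,\vol$ with $\psi$ periodic and subharmonic. So $\psi$ is a positive constant, and \eqref{eqn:EucLS} holds on $Y$ by Lemma~\ref{lma:relax}. By Proposition~\ref{prop:reg}, $X$ is a closed manifold with a scalar-flat $W^{2,p}$ metric $g$. The same argument shows that every smooth metric on $X$ with $\scal\geq0$ is scalar-flat.

Suppose that $\Ric(g)\neq0$, and construct $\tilde g$ as in the previous proof. Then $\|\scal(\tilde g)\|_{L^p}\leq Cs$ and $\int\scal(\tilde g)\,d\vol_{\tilde g}\geq cs/2$. By the Sobolev--Poincar\'e inequality, the first eigenvalue of $-a\Delta_{\tilde g}+\scal(\tilde g)$ is at least $c's-Cs^2>0$. So $\tilde g$ is conformal to a smooth metric of positive scalar curvature, a contradiction.

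Thus $g$ is Ricci-flat. Since $\pi_1(X)$ maps onto $\Gamma$, we have $b_1(X)\geq n$. By Bochner's theorem, $X$ is a flat torus.
\end{proof}

\appendix

\section{Two examples}\label{sec:append}

We first construct a space with dense singularities to which Theorem~\ref{thm:main} applies. Let $U_0=(1+|x|^2)^{(2-n)/2}$. Let $\zeta$ be a radial cutoff equal to $1$ near the origin. Let $U$ solve $\Delta U=\zeta\Delta U_0$, with $U$ radial and $U=U_0$ near the origin. Then $U$ is superharmonic and tends to a positive constant. After rescaling, $U^{4/(n-2)}\delta$ is asymptotically flat, has $\scal\geq0$, and contains a round spherical cap.

Write this cap as the graph of a uniformly convex function $f$. Choose points $a_i$ dense in a small ball, and a cutoff $\eta$ equal to $1$ near the closure of that ball. For small $\e$, the function
\[
f+\e\,\eta\sum_i2^{-i}|x-a_i|
\]
is convex. Replace the cap by its graph. The modified region has nonnegative Alexandrov curvature, so $\scal\geq0$ there by Bishop's inequality. It has a conical singularity over each $a_i$.

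Next we show that the RCD hypothesis cannot be dropped. Give $\R^n$ the length metric induced by $2\delta$ in the open unit ball and by $\delta$ elsewhere. This space is flat almost everywhere and is Euclidean outside a compact set, so $M_R=0$ for large $R$. It is not isometric to $\R^n$, because Euclidean spheres of radius slightly larger than $1$ violate the Euclidean isoperimetric inequality in it.

\end{document}
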